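\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\renewcommand{\tilde}{\widetilde}

\begin{document}
\title[Explicit estimates of nodal sets]{Nodal sets of Laplace eigenfunctions: an explicit upper estimate and the growth of the exponent with the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ be a Laplace eigenfunction with eigenvalue $\lambda$ on a compact $C^\infty$-smooth Riemannian manifold of dimension $n$. We prove that for every $\eps>0$
$$\HH^{n-1}(\{u=0\})\le C\lambda^{\frac{n-1}{2}+\eps},$$
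where $C$ depends on $\eps$ and on the manifold. We also prove that no exponent independent of the dimension is possible: for large $n$ there is a smooth metric on $S^2\times\T^{n-2}$ with a sequence of eigenfunctions whose nodal sets have volume at least $\lambda^{c\,n^{2/3}(\log n)^{-4/3}}$.
\end{abstract}
\maketitle

\section{Preliminaries}

Let $(M,g)$ be a compact connected $C^\infty$-smooth Riemannian manifold of dimension $n\ge2$ without boundary. Let $u$ be a real eigenfunction, $\Delta u+\lambda u=0$, $\lambda>0$, and put $Z_u=\{u=0\}$. Yau's conjecture predicts that the Hausdorff measure $\HH^{n-1}(Z_u)$ is comparable to $\lambda^{1/2}$. Donnelly and Fefferman \cite{DF} confirmed it for analytic metrics. For smooth metrics the lower bound is due to Logunov \cite{L2}, who also replaced the exponential upper bound of Hardt and Simon \cite{HS} by
\begin{equation}\label{poly}
\HH^{n-1}(Z_u)\le C(M,g)\,\lambda^{\alpha},\qquad \alpha=\alpha(n),
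\end{equation}
see \cite{L1}. The exponent is not computed there. The value given by the proof grows at least exponentially with $n$, because of the number of subdivisions in \cite[Corollary 4.2]{L1}.

Three recent preprints show that the conjectured upper bound holds for $n=2$ \cite{O1}, that it fails for $n=3,4$ \cite{O2}, and that for $n\ge5$ it fails by a factor $\lambda^{\eps_0}$ with some $\eps_0>0$ \cite{O3}. For Gevrey and quasianalytic metrics see \cite{He}, \cite{Li}. For general smooth metrics and $n\ge3$ we know of no earlier improvement of \eqref{poly}.

We prove (Theorem \ref{main}) that for every $\eps>0$
$$\HH^{n-1}(Z_u)\le C(M,g,\eps)\,\lambda^{\frac{n-1}2+\eps}.$$
In dimension three the bound is $\lambda^{1+\eps}$.

Since the exponent $1/2$ is not available, it is natural to ask whether some other exponent serves in all dimensions. Theorem \ref{example} shows that none does. If $\alpha_*(n)$ is the infimum of the exponents for which \eqref{poly} holds on all manifolds of dimension $n$, then the two theorems give
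$$c\,\frac{n^{2/3}}{(\log n)^{4/3}}\le\alpha_*(n)\le\frac{n-1}2$$
with an absolute constant $c>0$. We do not determine $\alpha_*(n)$ for any $n\ge3$.

\textbf{Definition.} The doubling index of $u$ in a geodesic ball $B_g(x,s)$ is
$$N(x,s)=\log\frac{\sup_{B_g(x,20s)}|u|}{\sup_{B_g(x,s)}|u|}.$$

The radius $s$ is always smaller than some $s_0(M,g)$. We use two known facts. The first is the doubling estimate of \cite{DF}: for eigenfunctions
\begin{equation}\label{DF}
N(x,s)\le C(M,g)\sqrt\lambda .
\end{equation}
The second goes back to \cite{HS}. If $u\not\equiv0$ solves $\Delta u+\lambda u=0$ in $B_g(x,20s)$, $0\le\lambda s^2\le1$ and $N(x,s)\le A$, then
\begin{equation}\label{HS}
\HH^{n-1}(Z_u\cap B_g(x,s))\le C(A,M,g)\,s^{n-1}.
\end{equation}
It also follows from the three balls inequality and \cite[Theorem 6.1]{L1}, applied to $u(x)e^{\sqrt\lambda t}$.

Both of our results rest on one differential inequality. For a vector $\xi\ne0$ and a symmetric matrix $H$ put
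$$\F(\xi,H)=\frac{H(\xi,\xi)}{|\xi|^2}+\max_{e\perp\xi,\ |e|=1}H(e,e).$$

\textbf{Definition.} An upper semicontinuous function $\phi$ on an open subset of $\R^n$, with values in $[-\infty,\infty)$, is a \emph{subsolution} if $\F(\nabla\psi(y),D^2\psi(y))\ge0$ whenever $\psi$ is smooth, $\nabla\psi(y)\neq0$, and $\phi-\psi$ has a finite local maximum at $y$.

In Section \ref{s2} we show that limits of $N^{-1}\log|u|$ are subsolutions. Section \ref{s3} contains the main new estimate, an $L^p$ bound for the growth of a subsolution in small balls. Sections \ref{s4} and \ref{s5} turn it into the upper bound. In Section \ref{s6} we construct, in high dimension, subsolutions whose growth decays very slowly with the scale, and in Section \ref{s7} we realize them by eigenfunctions.

Several ideas are borrowed. The induction over scales follows \cite{L1}. The inequality $\F\ge0$ expresses the failure of H\"ormander's condition for a Carleman estimate \cite[Chapter VIII]{Ho}. The use of such estimates to study limits of logarithms comes from \cite{O1}, where $n=2$ and the limits are subharmonic. The change of variables in Section \ref{s3} is of Alexandrov--Bakelman--Pucci type. Section \ref{s7} follows the scheme of \cite{O3}: wave packets, a random combination, an exact correction of two coefficients, and a warped circle. The new ingredient of the examples is Lemma \ref{profile}. No statement from \cite{O1,O2,O3} is used without proof.

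\section{Limit lemma}\label{s2}

Let $\phi_j:\Omega\to[-\infty,0]$ be functions on an open set $\Omega\subset\R^n$. Pass to a subsequence such that $\lim_j\sup_B\phi_j$ exists for every rational open ball $B\Subset\Omega$, and let $\phi(x)$ be the infimum of these limits over $B\ni x$. Then $\phi$ is upper semicontinuous. For compact $F$, open $U$ and continuous $\psi$ we have
\begin{equation}\label{lim}
\begin{aligned}
\limsup_j\,\sup_F(\phi_j-\psi)&\le\sup_F(\phi-\psi),\\
\liminf_j\,\sup_U(\phi_j-\psi)&\ge\sup_U(\phi-\psi).
\end{aligned}
\end{equation}
The first inequality follows by covering $F$ with finitely many small balls, and the second is immediate. We call $\phi$ a \emph{limit profile} of $\phi_j$.

\begin{lemma}\label{limit}
Let metrics $g_j$ converge smoothly to the Euclidean metric in $\Omega$, let $N_j\to\infty$, and let $\mu_j$ be constants with $\mu_j/N_j^2\to0$. If $\Delta_{g_j}u_j+\mu_ju_j=0$ and $|u_j|\le1$ in $\Omega$, then any limit profile $\phi$ of $N_j^{-1}\log|u_j|$ is a subsolution.
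\end{lemma}

\begin{proof}
Suppose that $\psi$ violates the definition at $y$. Adding $|x-y|^4$ and a constant to $\psi$, we may assume that $\phi(y)=\psi(y)$ and $\phi<\psi$ in $\bar B(y,4s)\setminus\{y\}$. Take $s$ so small that the Carleman estimate of Lemma \ref{carleman} holds in this ball.

By \eqref{lim} there is $c>0$ such that $|u_j|\le e^{N_j(\psi-c)}$ for $s\le|x-y|\le4s$ and large $j$. Elliptic estimates in balls of radius $1/N_j$ give $|\nabla u_j|\le CN_je^{N_j(\psi-c)}$ for $2s\le|x-y|\le3s$. Apply Lemma \ref{carleman} to $\zeta u_j$, where $\zeta\in C_0^\infty(B(y,3s))$ equals $1$ on $B(y,2s)$. We get
$$\|e^{-N_j\psi}u_j\|_{L^2(B(y,2s))}\le Ce^{-cN_j}.$$
Elliptic estimates at the same scale now give $|u_j|\le CN_j^{n/2}e^{N_j(\psi-c)}$ in $B(y,s)$. By \eqref{lim}, $\phi(y)\le\psi(y)-c$, a contradiction.
\end{proof}

\section{Growth of subsolutions in small balls}\label{s3}

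For a subsolution $\phi$ put $\Phi(x,r)=\max_{\bar B(x,r)}\phi$.

\begin{theorem}\label{growth}
Let $1\le q<2$ and $p>q$ satisfy
$$\theta:=\frac{2p}{p-q+n}-q>0.$$
Let $\phi\le0$ be a subsolution in $B(0,20)\subset\R^n$ with $\Phi(0,1)\ge-1$. Then for $0<r\le1/200$ the function $\Phi(\cdot,r)$ is finite in $B(0,2)$, and
\begin{equation}\label{Lp}
\int_{B(0,2)}\big(\Phi(x,100r)-\Phi(x,r)\big)^p\,dx\le C(n,p,q)\,r^q .
\end{equation}
\end{theorem}

If $p>n-1$, then $\theta>0$ for $q=1$, and hence for some $q>1$. This is the source of the exponent in our main estimate.

\begin{proof}
\emph{Step 1: regularization.} For $|x|<18$ and small $\eps>0$ put
$$\phi^\eps(x)=\max_{|y|\le19}\big[\max(\phi(y),-1/\eps)-\eps^{-3}|x-y|^2\big].$$
These functions are nonpositive and semiconvex, and they decrease to $\phi$ as $\eps\downarrow0$. They are also subsolutions. Indeed, let $\phi^\eps-\psi$ have a local maximum at $x$ with $\nabla\psi(x)\neq0$, and let $y$ be a maximizer above, so that $|x-y|\le\eps$. Then $\max(\phi,-1/\eps)-\psi(\cdot+x-y)$ has a local maximum at $y$. Since $\nabla\psi(x)\ne0$, we must have $\phi(y)>-1/\eps$, and the definition applies to $\phi$ at $y$.

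The maxima of $\phi^\eps$ over closed balls converge to those of $\phi$. By Fatou's lemma it suffices to prove \eqref{Lp}, and a uniform lower bound for $\Phi$, when $\phi$ is a semiconvex subsolution in $B(0,18)$. In this case $\Phi(x,r)=\max_{|w|\le1}\phi(x+rw)$ is Lipschitz and jointly semiconvex on $\mathcal U=\{r>0,\ |x|+r<16\}$.

We will use Alexandrov's theorem: at almost every point a semiconvex function has a second order Taylor expansion, and its gradient is differentiable relative to the set where it exists. We will also use the area formula for maps that are approximately differentiable at every point of a measurable set \cite[3.1.8, 3.2.5]{F}.

\emph{Step 2: change of variables.} Let $G$ be the set of points $y$ where $\phi$ is twice differentiable in this sense and $\nabla\phi(y)\ne0$. For $y\in G$ put $\nu=\nabla\phi/|\nabla\phi|$, and let $\kappa_1\ge\dots\ge\kappa_{n-1}$ be the eigenvalues of the form $D^2\phi/|\nabla\phi|$ on $\nu^\perp$. Testing with the Taylor polynomial plus $\eps|\cdot-y|^2$ and letting $\eps\to0$, we obtain
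\begin{equation}\label{nunu}
D^2\phi(\nu,\nu)\ge-\kappa_1|\nabla\phi|\quad\text{on }G.
\end{equation}
Put $T_ry=y-r\nu(y)$ and
$$G_r=\{y\in G:\ (T_ry,r)\in\mathcal U,\ \Phi(T_ry,r)=\phi(y)\}.$$
The balls $B(T_ry,r)$ increase with $r$, so the sets $G_r$ decrease. On $G_r$ the second order condition for a maximum on a sphere gives $r\kappa_i\le1$. Since $D\nu=(I-\nu\otimes\nu)D^2\phi/|\nabla\phi|$, the Jacobian of $T_r$ on $G_r$ is
$$J_r(y)=\prod_{i=1}^{n-1}(1-r\kappa_i)\ge0 .$$

For almost every $r$ the function $\Phi$ is twice differentiable at $(x,r)$ for almost every $x$. Fix such $r$, and let $X_r$ be the set of these $x$ for which $\partial_r\Phi>0$. Let $x\in X_r$ and let $y=x+rw$ be a maximum point of $\phi$ in $\bar B(x,r)$. We have
\begin{equation}\label{touch}
\phi(x'+r'w)\le\Phi(x',r'),\quad\text{with equality at }(x',r')=(x,r).
\end{equation}
As $\phi$ is semiconvex, it is therefore differentiable at $y$, with $\nabla\phi(y)=\nabla_x\Phi$ and $\nabla\phi(y)\cdot w=\partial_r\Phi>0$. By maximality $w=\nabla\phi(y)/|\nabla\phi(y)|$. So the maximum point is unique and equals
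$$Y(x)=x+r\nabla_x\Phi/|\nabla_x\Phi|.$$

By semiconvexity, $\phi\ge\phi(y)$ in $B(y+sw,s)$ for some $s>0$. Thus, near $x$, we have $\Phi(\cdot,r)\ge\Phi(x,r)$ in the ball $B(y+sw,r+s)$, whose boundary passes through $x$. Hence the eigenvalues of $D_x^2\Phi/|\nabla_x\Phi|$ on $w^\perp$ are at least $-1/(r+s)$, and $\det DY(x)>0$. By the area formula, preimages of null sets under $Y$ are null. It follows that $Y(x)\in G_r$ for almost every $x\in X_r$.

Conversely, if $y\in G_r$ and $\Phi$ is twice differentiable at $(T_ry,r)$, then \eqref{touch} shows that $T_ry\in X_r$ and $y=Y(T_ry)$. The area formula for $T_r$ now gives, for Borel functions $h\ge0$,
\begin{equation}\label{area}
\int_{X_r}h(Y(x))\,dx=\int_{G_r}h(y)J_r(y)\,dy .
\end{equation}

\emph{Step 3: the frequency.} Put $\beta(x,r)=r\partial_r\Phi\ge0$, using the right derivative. By \eqref{touch} and \eqref{nunu}, almost everywhere on $\{\beta>0\}$ we have $\partial_r^2\Phi\ge-\kappa_1\partial_r\Phi$, where $\kappa_1=\kappa_1(Y(x))$. That is,
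\begin{equation}\label{mono}
r\partial_r\beta\ge(1-r\kappa_1)\beta\ge0 .
\end{equation}
Almost everywhere on $\{\beta=0\}$ we have $\partial_r\beta=0$, and the singular part of $\partial_r\beta$ is nonnegative by semiconvexity. So $\beta(x,\cdot)$ is nondecreasing for almost every $x$. For $|x|\le3$ we have $\Phi(x,4)\ge-1$ and $\Phi(x,12)\le0$, whence $\beta\le1$ almost everywhere in $\{|x|\le3,\ r\le4\}$. This gives the lower bound $\Phi(x,r)\ge-1-\log(4/r)$ on that set.

Let $\eta=(3-|x|-r)_+^2$ and
$$I=\iint\beta^pr^{-q-1}\eta\,dx\,dr .$$
The integral is finite because $\beta=O(r)$ and $p>q$. Integrate $r^{-q}\eta$ against the positive measure $d_r(\beta^p)$ by parts. By \eqref{mono},
\begin{equation}\label{parts}
p\iint(1-r\kappa_1)\beta^pr^{-q-1}\eta\,dx\,dr\le qI+\iint\beta^pr^{-q}|\partial_r\eta|\,dx\,dr .
\end{equation}

\emph{Step 4: integration along rays.} We claim that
\begin{equation}\label{rays}
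\iint(1-r\kappa_1)\beta^pr^{-q-1}\eta\,dx\,dr\ge\frac{2}{p-q+n}\,I .
\end{equation}
On $X_r$ we have $\beta=r|\nabla\phi(Y(x))|$. By \eqref{area} and Fubini's theorem it is enough to fix $y\in G$ and prove that
$$\int(1-r\kappa_1)\,dm\ge\frac2{p-q+n}\int dm,\qquad dm=r^{p-q-1}J_r(y)\,\eta(T_ry,r)\mathbf 1_{G_r}(y)\,dr .$$
This is clear if $\kappa_1\le0$. If $\kappa_1>0$, then $m$ is carried by $(0,1/\kappa_1)$, and with $a=p-q+n-2$,
$$dm=j(r)\,r^{a-1}(1-r\kappa_1)\,dr,\qquad j(r)=\eta(T_ry,r)\mathbf 1_{G_r}(y)\prod_{i=2}^{n-1}\Big(\frac1r-\kappa_i\Big).$$
Since $|T_ry|+r$ is nondecreasing in $r$, the function $j$ is nonnegative and nonincreasing. The function $1-r\kappa_1$ is also nonincreasing. By Chebyshev's integral inequality, its mean with respect to $m$ is at least its mean with $j$ replaced by $1$, which is
$$\frac{\int_0^1t^{a-1}(1-t)^2\,dt}{\int_0^1t^{a-1}(1-t)\,dt}=\frac2{a+2}.$$
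This proves \eqref{rays}.

Note that $r|\partial_r\eta|\le\frac\theta2\eta+\frac2\theta r^2$. Since $\beta\le1$ and $q<2$, \eqref{parts} and \eqref{rays} give $\theta I\le\frac\theta2I+C$. So $I\le C(n,p,q)$. Finally, for $|x|\le2$ and $r\le1/200$, H\"older's inequality gives
$$\Big(\int_r^{100r}\beta(x,t)\frac{dt}t\Big)^p\le Cr^q\int_r^{100r}\beta^pt^{-q-1}\eta\,dt,$$
and \eqref{Lp} follows.
\end{proof}

\section{Doubling indices of small balls}\label{s4}

Given $A\ge1$, put $N^*(x,s)=\max\big(N(x,s),\,As\sqrt\lambda\big)$.

\begin{lemma}\label{cover}
Let $p>n-1$. There exist $\delta=\delta(n,p)\in(0,1/50)$ and $A=A(M,g,p)$ with the following property. Let $s\le1/A$, $\lambda\ge0$, and let $u\not\equiv0$ be a bounded solution of $\Delta u+\lambda u=0$ in $B_g(x,20s)$ with $N^*(x,s)\ge A$. Then $B_g(x,s)$ can be covered by at most $C(n)\delta^{-n}$ balls $B_g(x_i,\delta s)$, $x_i\in B_g(x,s)$, such that
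\begin{equation}\label{half}
\sum_i(\delta s)^{n-1}N^*(x_i,\delta s)^p\le\tfrac12\,s^{n-1}N^*(x,s)^p .
\end{equation}
\end{lemma}

\begin{proof}
Choose $q>1$ for which Theorem \ref{growth} applies. Use normal coordinates at $x$, rescaled so that $B_g(x,s)$ becomes $B(0,1)$. Let the points $x_i$ correspond to a fixed maximal $\delta/2$-separated set $\{w_i\}\subset B(0,1)$. For large $A$ the balls $B_g(x_i,\delta s)$ contain $B(w_i,\delta/2)$, so they form a cover, and $B_g(x_i,20\delta s)\subset B(w_i,21\delta)$.

Suppose that \eqref{half} fails for solutions $u_j$ with $A=A_j\to\infty$. Let $N_j$ be the corresponding values of $N^*(x,s)$, and normalize $\sup_{B(0,20)}|u_j|=1$. The rescaled eigenvalues are at most $N_j^2/A_j^2$. By Lemma \ref{limit} a limit profile $\phi$ of $N_j^{-1}\log|u_j|$ is a subsolution, and $\Phi(0,1)\ge-1$ by \eqref{lim}. Again by \eqref{lim}, for all $w\in B(w_i,\delta/4)$,
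$$\limsup_j\frac{N(x_i,\delta s)}{N_j}\le\Phi(w,25\delta)-\Phi(w,\delta/4).$$
The balls $B(w_i,\delta/4)$ are disjoint, and $A_j\delta s\sqrt\lambda\le\delta N_j$. Hence \eqref{Lp} gives
$$\limsup_j\ \delta^{n-1}\sum_i\Big(\frac{N^*(x_i,\delta s)}{N_j}\Big)^p\le C(n,p)\,(\delta^{q-1}+\delta^{p-1}).$$
If $\delta$ was chosen small enough, the right-hand side is less than $1/2$. This is a contradiction.
\end{proof}

\section{Upper estimates for the nodal volume}\label{s5}

\begin{theorem}\label{local}
For every $p>n-1$ there exist $s_0,C>0$, depending on $M,g,p$, such that the following holds. If $s\le s_0$, $\lambda\ge0$, and $u\not\equiv0$ is a bounded solution of $\Delta u+\lambda u=0$ in $B_g(x,20s)$, then
$$\HH^{n-1}(Z_u\cap B_g(x,s))\le Cs^{n-1}\big(1+N(x,s)+s\sqrt\lambda\big)^p .$$
\end{theorem}

\begin{proof}
Take $A$ from Lemma \ref{cover}. Call a ball $B_g(y,t)$ bad if $N^*(y,t)\ge A$ and good otherwise. The estimate \eqref{HS} applies to good balls, so we may assume that $B_g(x,s)$ is bad. Cover it using Lemma \ref{cover}, cover each bad ball of this cover in the same way, and so on. By \eqref{half}, the bad balls of generation $k$ satisfy
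$$\sum t^{n-1}\le\sum t^{n-1}N^*(y,t)^p\le2^{-k}s^{n-1}N^*(x,s)^p .$$
In particular, the points that lie in bad balls of all generations form a set of zero $\HH^{n-1}$-measure. Every other point of $B_g(x,s)$ lies in a good child of a bad ball. By \eqref{HS}, the good children of a bad ball of radius $t$ carry nodal volume at most $Ct^{n-1}$. It remains to sum over $k$.
\end{proof}

\begin{theorem}\label{main}
Let $(M,g)$ be a compact connected $C^\infty$-smooth Riemannian manifold of dimension $n\geq2$ without boundary, and let $\eps>0$. There is $C=C(M,g,\eps)$ such that every eigenfunction $u$ with eigenvalue $\lambda>0$ satisfies
$$\HH^{n-1}(Z_u)\le C\lambda^{\frac{n-1}2+\eps}.$$
\end{theorem}

\begin{proof}
Take $p=n-1+2\eps$, cover $M$ by finitely many balls of radius $s_0$, and combine Theorem \ref{local} with \eqref{DF}.
\end{proof}

\section{Profile lemma}\label{s6}

We turn to the examples. Put $\T=\R/4\mathbb Z$, and write points of $\R^2\times\T^{d-2}$ as $y=(z,x)$. A pair $(\xi,H)$ is called \emph{strict} if $\xi\ne0$ and $\F(\xi,H)>0$.

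\begin{lemma}\label{profile}
For every large integer $m$ there exist
$$d\le Cm\log m,\qquad 0<\sigma\le C\Big(\frac{\log m}m\Big)^{2/3},$$
where $C$ is absolute, a number $c_0>0$, a compact set $\mathcal J$ of strict pairs in $\R^d$, and a smooth function $\phi_*$ on $[1,3]$ with $\log t-\phi_*(t)$ strictly increasing, such that the following holds. For every large integer $K$ there are a function $\phi$ on $\{|z|\le3\}\subset\R^2\times\T^{d-2}$ and a compact set $E\subset\{|z|\le1/2\}$ with these properties.
\begin{enumerate}
\item[(a)] $\phi=\phi_*(|z|)$ for $|z|\ge1$.
\item[(b)] $|E|\ge c_0(3/4)^K$.
\item[(c)] For every $y\in\{|z|\le2\}$ there are $k\in\{0,\dots,K\}$ and $(\xi,H)\in\mathcal J$ such that
$$\phi(y+2^{-k}w)\ge\phi(y)+2^{-\sigma k}\big(\xi\cdot w+\tfrac12H(w,w)\big),\qquad|w|\le c_0 .$$
If $k<K$, then also $\dist(y,E)\ge c_02^{-k}$.
\end{enumerate}
\end{lemma}

The function $\phi$ resembles the power $\sigma$ of the distance to a Cantor set of codimension less than $1/2$. The construction exploits the fact that, in an economical covering of a high-dimensional space by balls, most points are very close to the boundary of every ball that contains them.

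\begin{proof}
The constants $C$ and $O(\cdot)$ are absolute, $C_m$ depends on $m$ only, and $o(\cdot)$ refers to $m\to\infty$. Put
$$\eps=\frac{21\log m}m,\quad\gamma=10\eps^{2/3},\quad L=\lceil3\log_2m\rceil,\quad r_j=\eps2^{-j},\quad\rho_j=\frac{r_j}\gamma,$$
and $\sigma=C_0\gamma$, where $C_0\ge2$ is an absolute constant chosen in Step 2. Note that $2^{-L}=o(\gamma^3)$ and $\rho_0=o(1)$.

\emph{Step 1: the Cantor set.} By Lemma \ref{rogers} there is a finite set $\Lambda\subset\T^m$ such that $\dist(\cdot,\Lambda)<\pi/2$, the function $f=\cos\dist(\cdot,\Lambda)$ is at least $\eps/6$ everywhere, and $f\le\eps/2$ on at least $3/4$ of the torus.

Let $\ell=2L+1$ and $d=2+m\ell$. Split $x$ into blocks $x^{(j)}\in\T^m$, indexed by $j$ modulo $\ell$. Fix a smooth convex function $\chi$ with $\chi(t)=0$ for $t\le1$ and $\chi(t)=t-2$ for $t\ge3$. Then $0\le\chi'\le1$, $(\chi')^2\le C\chi$, and $t-2\le\chi(t)\le t$ for $t\ge0$. Define
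$$f_j=2^{-j}f(2^jx^{(j)}),\quad h_j=r_j\chi(f_j/r_j)\quad(j>L),\qquad h_L=r_L\chi(|z|/r_L),$$
$$\rho=\Big(\sum_{j\ge L}h_j^2\Big)^{1/2},\qquad E=\{h_L=h_{L+1}=\dots=h_{K+L}=0\}.$$
Almost everywhere $|\nabla h_j|^2\le\min(1,Ch_j/r_j)$. Also $h_j\le\rho$, and $h_j\le2^{-j}$ for $j>L$. Summing separately over $r_j>\rho$ and $r_j\le\rho$, we get $\sum h_j|\nabla h_j|\le C_m\rho$. So $\rho$ is $C_m$-Lipschitz.

To prove (b), let $S\subset\T^m$ be the union of the dyadic cubes of side $4\cdot2^{-\ell}$ that meet $\{f\le\eps/2\}$. Their diameter is less than $\eps/2$, so $h_j=0$ whenever $2^jx^{(j)}\in S$. For different $j$ these events depend on disjoint sets of binary digits of $x$, so they are independent. Each has probability at least $3/4$. Since $h_L=0$ for $|z|\le r_L$, we get (b).

\emph{Step 2: gluing.} Let $K>L$. Put
$$W_k=\begin{cases}\displaystyle(1+\gamma)(|z|+r_k)^2+\sum_{L<j\le k+L}h_j^2,&0\le k\le L,\\[3mm]
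\displaystyle(1+\gamma)(f_k^2+f_{k+1}^2)+\sum_{L\le j\le k+L,\ j\ne k,k+1}h_j^2,&L<k\le K,\end{cases}$$
$$\phi_k=\rho_k^\sigma\Big[1+\frac\sigma{2\gamma}\big((W_k/\rho_k^2)^\gamma-1\big)\Big],\qquad\Omega_k=\{\rho_k/4<\rho<4\rho_k\}.$$
Here and in \eqref{active} the upper restriction on $\rho$ is omitted for $k=0$, and the lower one for $k=K$. Define
$$\phi(y)=\max\{\phi_k(y):\ y\in\Omega_k\}.$$
For $|z|\ge1$ only $k=0$ occurs, and $\phi_0$ is a function $\phi_*(|z|)$ with $t\phi_*'(t)\le2\sigma<1$ on $[1,3]$. This gives (a).

The triangle inequality in $\ell^2$ gives $|\sqrt{W_k}-\rho|\le\gamma\rho+Cr_k$. Let $t=\log(\rho/\rho_k)$. If $|t|\le\log4$, then $W_k=\rho^2(1+O(\gamma))$, and therefore
$$\phi_k=\rho^\sigma e^{-\sigma t}\big(1+\sigma t+O(\sigma\gamma)\big)=\rho^\sigma\big(1-\tfrac12\sigma^2t^2+O(\sigma\gamma+\sigma^3)\big).$$
If $|t|\ge\log2$, passing to the appropriate neighbor $k\pm1$ decreases $t^2$ by at least $\log^22$. When $C_0$, and then $m$, are large, this increases $\phi_k$. So an index $k$ at which the maximum $\phi(y)$ is attained satisfies
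\begin{equation}\label{active}
\rho_k/2<\rho(y)<2\rho_k .
\end{equation}
Fix $y$ and such $k$. Since $\rho$ is Lipschitz, $\bar B(y,c_02^{-k})\subset\Omega_k$ for small $c_0=c_0(m)$, and $\phi\ge\phi_k$ in this ball. On $E$ we have $\rho\le2^{-K-L}<\rho_K/4$, so the ball misses $E$ if $k<K$.

\emph{Step 3: a smooth minorant.} For $L<j\le k+L$ choose a point of $\Lambda$ nearest to $2^jx^{(j)}(y)$. Define $\tilde f_j,\tilde h_j$ as $f_j,h_j$, but with the distance to this one point. Put $\tilde h_L=h_L$. For $k\le L$ replace $(|z|+r_k)^2$ by $|z+r_ke|^2$, where $e$ is a unit vector with $z(y)=|z(y)|e$. These substitutions turn $W_k$ into a smooth function $\tilde W$ with $\tilde W(y)=W_k(y)$. For small $c_0$ we have $0\le\tilde f_j\le f_j$ in $\bar B(y,c_02^{-k})$, and so $\tilde W\le W_k$ there. We claim that at $y$
\begin{equation}\label{claim}
|\nabla\tilde W|\ge\frac{r_k}{10},\qquad\F(\nabla\tilde W,Q)\ge\gamma,\quad\text{where }Q=D^2\tilde W-(1-\gamma)\frac{\nabla\tilde W\otimes\nabla\tilde W}{\tilde W}.
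\end{equation}

Write $\tilde W=\sum c_iv_i^2$ with $c_i\in\{1,1+\gamma\}$, regarding $|z+r_ke|^2$ as a sum of two squares. By the Cauchy--Schwarz inequality,
$$Q\ge\sum c_iQ[v_i],\qquad Q[v]=2vD^2v-(2-4\gamma)\nabla v\otimes\nabla v .$$
Let $s_j\in[0,\pi/2)$ be the distance to the chosen point of $\Lambda$, and let $e_j$ be the radial unit vector. At $y$, on the block $x^{(j)}$,
\begin{equation}\label{cos}
\nabla\tilde f_j=-\sin s_j\,e_j,\qquad\tilde f_jD^2\tilde f_j=-\cos^2s_j\,e_j\otimes e_j-\frac{\sin s_j\cos s_j}{s_j}(I-e_j\otimes e_j).
\end{equation}
There are three kinds of terms.

\emph{The terms $\tilde h_j^2$ with $j\ge k-L$.} By \eqref{cos}, $\tilde f_jD^2\tilde f_j\ge\nabla\tilde f_j\otimes\nabla\tilde f_j-I$, and the right-hand side is nonpositive. Since $\chi$ is convex, $\tilde h_jD^2\tilde h_j\ge\vartheta\tilde f_jD^2\tilde f_j$ with $\vartheta=\chi'h_j/f_j\in[0,1]$. Hence $Q[\tilde h_j]\ge-2I$ on its block. The same holds for $h_L$ on the $z$-plane, because $h_L$ is convex and $1$-Lipschitz.

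\emph{The two terms with weight $1+\gamma$.} Let $k>L$ and $j\in\{k,k+1\}$. By \eqref{active}, $\cos s_j\le2^{k+1}(\rho+2r_k)\le6\eps/\gamma$, so $\cos^2s_j\le\gamma/25$. By \eqref{cos} the radial eigenvalue of $Q[\tilde f_j]$ is $-2+4\gamma\sin^2s_j\ge-2+2\gamma$, and the others are at least $-1$. Hence $(1+\gamma)Q[\tilde f_j]\ge-2I$. On the plane $\Pi$ spanned by $e_k,e_{k+1}$, the sum of these two terms has Hessian at least
$$(1+\gamma)\big(2-4\max(\cos^2s_k,\cos^2s_{k+1})\big)\ge2+\tfrac32\gamma .$$
Its derivative along $e_k$ has modulus at least $f_k\ge r_k/6$. For $k\le L$ the same three bounds hold with $\Pi$ the $z$-plane and $e$ in place of $e_k$.

\emph{The terms $\tilde h_j^2$ with $j<k-L$.} Here $h_j\le2\rho_k$, so
$$|\nabla\tilde h_j|^2\le C2^{j-k}/\gamma,\qquad\tilde h_jD^2\tilde h_j\ge-2^jh_jI\ge-2^{j-k}I .$$
Since $2^{-L}=o(\gamma^3)$, all these terms together contribute at least $-o(\gamma)I$ to $\sum c_iQ[v_i]$ and to $D^2\tilde W$. Their contribution to $\nabla\tilde W$ is $o(\gamma\rho_k)=o(r_k)$.

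The terms of the first two kinds depend on pairwise disjoint groups of variables. So $|\nabla\tilde W|\ge r_k/10$, $Q\ge-(2+o(\gamma))I$, and $D^2\tilde W\ge2+\frac32\gamma-o(\gamma)$ on $\Pi$. The plane $\Pi$ contains a unit vector orthogonal to $\nabla\tilde W$, and on this vector $Q$ and $D^2\tilde W$ agree. This proves \eqref{claim}.

\emph{Step 4: uniformity.} For $|w|\le c_0$ the function $U(w)=4^k\tilde W(y+2^{-k}w)$ satisfies $U\ge1/C_m$ and $\|U\|_{C^3}\le C_m$. Indeed, there are at most $\ell+2$ terms of the first two kinds. The derivatives of orders $1,2,3$ of a rescaled term of the third kind are at most $C_m2^{(j-k)/2}$, which is summable over $j$.

Let $\tilde\phi_k$ be $\phi_k$ with $\tilde W$ in place of $W_k$. Then $2^{\sigma k}\tilde\phi_k(y+2^{-k}w)$ is an increasing affine function of $U^\gamma$ whose coefficients do not depend on $k$, and $D^2(U^\gamma)=\gamma U^{\gamma-1}Q$ at $w=0$. By \eqref{claim}, its gradient and Hessian at $w=0$ lie in a compact set of strict pairs depending on $m$ only. Subtract a small multiple of $I$ from the Hessian and decrease $c_0$ to absorb the Taylor remainder. This gives (c).
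\end{proof}

\section{Eigenfunctions with big nodal sets}\label{s7}

Fix $m$ and the objects of Lemma \ref{profile}. Let $X=S_R^2\times\T^{d-2}$ with the product metric $g_0$, where $S_R^2\subset\R^3$ is the sphere of radius $R$. We use the first two coordinates $z\in\R^2=\mathbb C$ as a chart near the north pole; sets such as $\{|z|\le3\}$ refer to this chart. Consider the eigenvalue problem
\begin{equation}\label{ab}
\dv(a\nabla u)+\lambda bu=0\quad\text{on }X.
\end{equation}
Call a pair of smooth functions $(a,b)$ admissible if $a-1$ and $b-1$ have compact support in $\{|z|<2\}$ and $C^1$-norms less than $1/R$. The number $R\geq2$ will be large in terms of $\mathcal J$. Let $e$ be a coordinate vector of the torus.

\begin{lemma}\label{step}
Let $(a,b)$ be admissible and let $l\ge2$. Arbitrarily close to $(a,b)$ in $C^l$ there is an admissible pair for which \eqref{ab} has a simple eigenvalue $\lambda>l$ whose eigenfunction satisfies, for some $t\in(0,1)$,
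\begin{equation}\label{sign}
\big|\{y\in\{|z|\le1\}:\ u(y)u(y+te)<0\}\big|>t\,\lambda^{1/(7\sigma)}.
\end{equation}
\end{lemma}

\begin{proof}
We take a large integer $J$ and then let the integer $N$ tend to infinity. The exponents $B,B_1,B_2$ below depend on $m$ only. Put
$$\lambda=N(N+1)/R^2,\qquad K=\lfloor(2\sigma)^{-1}\log_2N\rfloor,\qquad t=2^{-K}.$$
Take $\phi$ and $E$ from Lemma \ref{profile}. By (c), $\phi$ is $C_m2^K$-Lipschitz on $\{|z|\le2\}$.

Choose $1<t_1<\dots<t_5<2$ so that $a-1$ and $b-1$ are supported in $\{|z|<t_1\}$. Add a constant to $\phi$ so that $\phi=\log|z|$ for $|z|=t_3$. Put $\omega=e^{N\phi}$ for $|z|\le t_3$, and $\omega=|z|^N$ for $t_3\le|z|\le2$. By (a), $e^{N\phi}\le\omega$ everywhere and $|z|^N\le\omega$ for $|z|\ge1$. Moreover, for some $c>0$,
\begin{equation}\label{gap}
|z|^N\le e^{-cN}\omega\quad(t_1\le|z|\le t_2),\qquad e^{N\phi}\le e^{-cN}\omega\quad(|z|\ge t_4).
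\end{equation}
The spherical harmonic $u_0=\re z^N$ solves \eqref{ab} on $X\setminus\{|z|<t_1\}$, and $|u_0|+|\nabla u_0|\ge|z|^N$ for $1\le|z|\le2$.

\emph{Wave packets.} For $y\in\{|z|\le t_4\}$ take $k$ and $(\xi,H)$ from (c), and put $\tau=N2^{-\sigma k}\in[N^{1/2},N]$. In the coordinates $y+2^{-k}w$, the operator $4^{-k}(\dv a\nabla+\lambda b)$ has the form required in Lemma \ref{packet}, with $V=4^{-k(1-\sigma)}b\lambda/N^2$. The smallness assumptions of that lemma hold if $R$ is large. All derivatives of the coefficients are bounded independently of $y$ and $N$.

Multiply the packets of Lemma \ref{packet} by $e^{N\phi(y)}$, and those with $i\ge1$ also by $2^{-k}$. We obtain functions $v_{y,0},\dots,v_{y,d}$, supported in $B(y,2^{-k}N^{-1/6})$, whose jets $(v,\partial v)$ at $y$ are $e^{N\phi(y)}$ times the standard basis of $\R^{d+1}$. By (c), their derivatives are bounded by powers of $N$ times $e^{N\phi}$. Hence there is $B_1$ such that their jet matrix is $e^{N\phi}(I+o(1))$ throughout $B(y,N^{-B_1})$.

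Let $y$ run over a maximal $N^{-B_1}$-separated subset of $\{|z|\le t_4\}$ and put
$$u=\zeta u_0+v,\qquad v=\sum_{y,i}c_{y,i}v_{y,i}.$$
Here $c_{y,i}$ are independent and uniformly distributed in $[-1,1]$, and $\zeta$ is a fixed smooth function with $\zeta=0$ on $\{|z|\le t_1\}$ and $\zeta=1$ on $X\setminus\{|z|<t_2\}$. The residual $\mathcal R=\dv(a\nabla u)+\lambda bu$ is supported in $\{|z|<t_5\}$. By Lemma \ref{packet}, (c) and \eqref{gap}, for $|\alpha|\le J$ and large $N$,
\begin{equation}\label{bounds}
\begin{gathered}
|\partial^\alpha v|\le N^{B(1+|\alpha|)}e^{N\phi},\qquad|\partial^\alpha u|\le N^{B(1+|\alpha|)}\omega,\\
|\partial^\alpha\mathcal R|\le N^{B(1+|\alpha|)-J/2}\omega
\end{gathered}
\end{equation}
on $\{|z|\le2\}$, for all values of the coefficients.

\emph{Choice of the coefficients.} Where $\omega\ge N^{2B+1}e^{N\phi}$, the term $u_0$ dominates and $|u|+|\nabla u|\ge\omega/2$. The remaining part $\Sigma$ of $\{|z|\le2\}$ lies in $\{|z|\le t_4\}$ by \eqref{gap}. At each point of $\Sigma$ the random vector $e^{-N\phi}(u,\partial u)\in\R^{d+1}$ has density at most $C_m$, as one sees by conditioning on all coefficients except those of the nearest center.

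By \eqref{bounds}, for some $B_2$ this vector is $N^{B_2}$-Lipschitz in balls of radius $N^{-B_2}$ centered in $\Sigma$. Put $\eta=N^{-B_2d-1}$ and take an $\eta N^{-B_2}$-net in $\Sigma$ with at most $C_m(N^{B_2}/\eta)^d$ points. The probability that the vector has length at most $2\eta$ at some point of the net is at most $C_m(N^{B_2}/\eta)^d\eta^{d+1}=C_m/N$. So with probability $1-o(1)$
\begin{equation}\label{jet}
|u|+|\nabla u|\ge N^{-B_2d-2B-3}\omega\quad\text{on }\{|z|\le2\}.
\end{equation}

Let $y\in E$. By the last assertion of (c), a packet whose support contains $y$ has $k=K$. Its support has diameter less than $t$, so it does not contain $y+te$. Thus $u(y)$ and $u(y+te)$ are independent, symmetric and almost surely nonzero, and they have opposite signs with probability $1/2$. It follows that with probability at least $1/3$ the set in \eqref{sign} has measure at least
$$|E|/4\ge\tfrac14c_0\,t\,(3/2)^K>t\,\lambda^{1/(7\sigma)}.$$
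Here we used $\lambda\le N^2$ and $\frac14\log_2\frac32>\frac17$. Fix coefficients for which both \eqref{sign} and \eqref{jet} hold.

\emph{Exact equation.} Put $h=-\mathcal R/(u^2+|\nabla u|^2)$, extended by zero outside $\{|z|<t_5\}$, and
$$a'=a+uh,\qquad b'=b+\lambda^{-1}\big(hu-\dv(h\nabla u)\big).$$
Then $\dv(a'\nabla u)+\lambda b'u=\mathcal R+h(|\nabla u|^2+u^2)=0$. By \eqref{bounds} and \eqref{jet}, the $C^l$-norms of $a'-a$ and $b'-b$ are at most $N^{C(m,l)-J/2}$, since the powers of $\omega$ cancel. For large $J$ they tend to zero.

\emph{Simplicity.} Take $0\le\psi\in C_0^\infty(\{|z|<1\})$, $\psi\not\equiv0$, and put
$$a_s=a'+s\psi u^2,\qquad b_s=b'-s\lambda^{-1}\big(2\psi|\nabla u|^2+u\dv(\psi\nabla u)\big).$$
The function $u$ solves \eqref{ab} for all these pairs. Write $\int(a_s\nabla w\cdot\nabla w'-\lambda b_sww')$ as $\mathcal B_0(w,w')+s\mathcal B_1(w,w')$. Integration by parts gives
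$$\mathcal B_1(w,w)=\int\psi\,|u\nabla w-w\nabla u|^2 .$$
Suppose that $\lambda$ is multiple for a sequence $s\downarrow0$. Choose eigenfunctions $w_s\perp u$ of unit $L^2$-norm. By elliptic regularity a subsequence converges smoothly to an eigenfunction $w\perp u$ of the pair $(a',b')$. Since $\mathcal B_0(w_s,w)=0$, we have $\mathcal B_1(w_s,w)=0$, and so $\mathcal B_1(w,w)=0$. Then $w$ is a constant multiple of $u$ on an open set, and hence everywhere by unique continuation. This is impossible. So $(a_s,b_s)$ is the required pair for small $s>0$.
\end{proof}

\begin{theorem}\label{example}
There is an absolute constant $c>0$ such that, for every sufficiently large $n$, the manifold $S^2\times\T^{n-2}$ has a $C^\infty$-smooth metric and eigenfunctions $u_l$ of this metric with eigenvalues $\lambda_l\to\infty$ and
$$\HH^{n-1}(Z_{u_l})\ge\lambda_l^{\,c\,n^{2/3}(\log n)^{-4/3}}.$$
\end{theorem}

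\begin{proof}
Choose $m$ comparable to $n/\log n$ so that $d<n$. Then $1/\sigma\ge cn^{2/3}(\log n)^{-4/3}$.

A simple eigenvalue of \eqref{ab} and its normalized eigenfunction, in the uniform norm, depend continuously on $(a,b)\in C^1$. By Fatou's lemma the conclusion of Lemma \ref{step} therefore persists in a $C^1$-neighborhood of the pair it provides. Start from $(1,1)$ and apply the lemma for $l=2,3,\dots$. Make the $l$-th perturbation smaller than $2^{-l}$ in $C^l$, and so small that the limit stays in all the earlier neighborhoods. The limit $(a,b)$ is a smooth positive pair. For every $l$ it has an eigenfunction $u_l$ with $\lambda_l>l$ that satisfies \eqref{sign}.

On $X\times\T^{n-d}$ consider the metric
$$g=\frac ba\,g_0+a^db^{2-d}\,d\theta_1^2+d\theta_2^2+\dots+d\theta_{n-d}^2 .$$
Its volume density with respect to the product metric is $b$. So $\Delta_gu=b^{-1}\dv(a\nabla u)$ for functions independent of $\theta$, and the $u_l$ are eigenfunctions of $\Delta_g$.

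If $u_l(y)u_l(y+te)<0$, then the segment $[y,y+te]$ meets $Z_{u_l}$. Hence the volume of the set of such $y$ is at most $t$ times the integral, over the circles in the direction $e$, of the number of zeros on the circle. By Eilenberg's inequality \cite[2.10.25]{F} this integral is at most $C\HH^{n-1}(Z_{u_l})$, with $C$ independent of $l$. Now \eqref{sign} gives $\HH^{n-1}(Z_{u_l})\ge\lambda_l^{1/(8\sigma)}$ for large $l$.
\end{proof}

\section{Auxiliary lemmas}

The first lemma is H\"ormander's Carleman estimate \cite{Ho}. We include the proof because we need it uniformly in $j$.

\begin{lemma}\label{carleman}
Let $g_j,\mu_j,N_j$ be as in Lemma \ref{limit}. Let $\psi$ be smooth, $\nabla\psi(y)\ne0$ and $\F(\nabla\psi(y),D^2\psi(y))<0$. There are a ball $B$ centered at $y$ and $c>0$ such that for large $j$ and all real $v\in C_0^\infty(B)$
$$\|e^{-N_j\psi}(\Delta_{g_j}+\mu_j)v\|_{L^2}^2\ge cN_j^3\|e^{-N_j\psi}v\|_{L^2}^2 .$$
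\end{lemma}

\begin{proof}
We omit $j$. Gradients, the Hessian $\psi''$ and integrals refer to $g_j$. Choose a number $b$ with
$$\max_{e\perp\nabla\psi,\,|e|=1}D^2\psi(e,e)<b<-D^2\psi(\nabla\psi,\nabla\psi)/|\nabla\psi|^2$$
at $y$ in the Euclidean metric. Then in a small ball $B$, for large $j$ and all vectors $X$,
$$b|X|^2-\psi''(X,X)\ge-C\langle X,\nabla\psi\rangle^2,\qquad-b|\nabla\psi|^2-\psi''(\nabla\psi,\nabla\psi)\ge c .$$
Put $w=e^{-N\psi}v$. Then $e^{-N\psi}(\Delta+\mu)v=Sw+Aw$, where
$$Sw=\Delta w+(N^2|\nabla\psi|^2+\mu)w,\qquad Aw=N\big(2\langle\nabla\psi,\nabla w\rangle+w\Delta\psi\big).$$
Integration by parts gives
\begin{align*}
2(Sw,Aw)-4Nb(Sw,w)={}&4N\int\big(b|\nabla w|^2-\psi''(\nabla w,\nabla w)\big)+N\int(\Delta^2\psi-4b\mu)w^2\\
&+4N^3\int\big(-b|\nabla\psi|^2-\psi''(\nabla\psi,\nabla\psi)\big)w^2 .
\end{align*}
We also have $\|\langle\nabla\psi,\nabla w\rangle\|^2\le CN^{-2}\|Aw\|^2+C\|w\|^2$ and $4Nb(Sw,w)\ge-\|Sw\|^2-4N^2b^2\|w\|^2$. Since $\mu=o(N^2)$, we conclude that
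$$\|Sw+Aw\|^2\ge(1-C/N)\|Aw\|^2+(4c-o(1))N^3\|w\|^2 .\qedhere$$
\end{proof}

The next lemma is a simple case of the random covering method of Rogers \cite{R}.

\begin{lemma}\label{rogers}
Let $m$ be large and $\eps=21m^{-1}\log m$. There is a finite set $\Lambda\subset\T^m$ such that $\dist(\cdot,\Lambda)\le\pi/2-\eps/5$ everywhere, and $\dist(\cdot,\Lambda)\ge\pi/2-\eps/2$ on at least $3/4$ of $\T^m$.
\end{lemma}

\begin{proof}
Let $s=\pi/2-\eps/4$, and let $v$ be the fraction of $\T^m$ occupied by a ball of radius $s$. Take $\lceil m^2/v\rceil$ independent uniform points. A given point is farther than $s$ from all of them with probability at most $e^{-m^2}$. The grid of mesh $m^{-2}$ has $(4m^2)^m$ points, so for some outcome $\Lambda$ all of them are within $s$ of $\Lambda$. Then $\dist(\cdot,\Lambda)\le s+1/m\le\pi/2-\eps/5$. The balls of radius $s-\eps/4$ centered in $\Lambda$ occupy a fraction at most $2m^2(1-\eps/(4s))^m\le2m^2e^{-m\eps/7}=2/m$.
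\end{proof}

The last lemma is a complex WKB construction, as in \cite{O3}.

\begin{lemma}\label{packet}
Let $\mathcal J$ be a compact set of strict pairs in $\R^d$. There is $\delta>0$ with the following property. Let
$$P=P_0+\tau^2V,\qquad P_0=\sum a^{ij}\partial_i\partial_j+\sum b^i\partial_i,$$
have smooth real coefficients in the unit ball, with $a=(a^{ij})$ symmetric, $\|a-I\|_{C^1}\le\delta$ and $\|V\|_{C^1}\le\delta$. Let $(\xi,H)\in\mathcal J$, $q(w)=\xi\cdot w+\frac12H(w,w)$, $J\in\mathbb N$ and $\tau\ge\tau_0$. Then there are real functions $v_0,\dots,v_d\in C_0^\infty(B(0,\tau^{-1/3}))$ whose jets $(v_i,\nabla v_i)(0)$ form the standard basis of $\R^{d+1}$, and
$$|\partial^\alpha v_i|\le C\tau^{1+|\alpha|}e^{\tau q},\qquad|\partial^\alpha Pv_i|\le C\tau^{-J}e^{\tau q},\qquad|\alpha|\le J .$$
The constants $C,\tau_0$ depend only on $\mathcal J$, $J$ and bounds for finitely many derivatives of the coefficients.
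\end{lemma}

\begin{proof}
Dot products are complex bilinear. We look for a polynomial $S$ with $S(0)=0$ such that $\mathcal E=a\nabla S\cdot\nabla S+V$ vanishes to order $J'=7J+6$ at the origin. Put $\zeta=\nabla S(0)$ and $\Gamma=D^2S(0)$.

First let $a=I$ and $V=0$. Let $\nu=\xi/|\xi|$, and let $e$ attain the maximum in the definition of $\F(\xi,H)$. Put $\zeta=|\xi|(\nu+ie)$ and $H_1=H-\frac12\F(\xi,H)I$. Since $H_1(\nu,\nu)+H_1(e,e)=0$, there is a real symmetric matrix $H_2$ of bounded norm with $H_2e=H_1\nu$ and $H_2\nu=-H_1e$. Then $\Gamma=H_1+iH_2$ satisfies $\Gamma\zeta=0$, so $\mathcal E$ and $\nabla\mathcal E$ vanish at $0$.

In general, change $\operatorname{Im}\zeta$ by $O(\delta)$ to achieve $\mathcal E(0)=0$, and put $\zeta'=a(0)\zeta$. The map $\Gamma\mapsto\Gamma\zeta'$ from complex symmetric matrices to $\mathbb C^d$ has a bounded right inverse, so a change of $\Gamma$ by $O(\delta)$ achieves $\nabla\mathcal E(0)=0$. For small $\delta$ we still have $\re\zeta=\xi$ and $\re\Gamma\le H-cI$.

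The operator $\zeta'\cdot\nabla$ maps homogeneous polynomials of degree $k+1$ onto those of degree $k$, with a bounded right inverse. For $k\ge2$ the part of $\mathcal E$ of degree $k$ is $2\zeta'\cdot\nabla S_{k+1}$ plus terms determined by the lower homogeneous parts of $S$. So $S$ can be completed degree by degree. In the same way, with $\mathcal T=2a\nabla S\cdot\nabla+P_0S$ and $A_{-1}=0$, we find polynomials $A_0,\dots,A_{J'}$ such that
$$\mathcal TA_k+P_0A_{k-1}=O(|w|^{J'}),\qquad A_k(0)=0\ \text{ for }k\ge1 .$$
The jet of $A_0$ at $0$ may be prescribed freely, subject to $\mathcal TA_0(0)=0$.

Put $A=\sum\tau^{-k}A_k$. Then
$$e^{-\tau S}P(Ae^{\tau S})=\tau^2\mathcal EA+\tau\mathcal TA+P_0A .$$
For $|w|\le\tau^{-1/3}$ this expression and its derivatives up to order $J$ are $O(\tau^{-2J})$, and $\re S\le q-c'|w|^2$ if $\tau$ is large. Multiply $\re(Ae^{\tau S})$ by a cutoff at scale $\tau^{-1/3}$. The new error terms carry a factor $e^{-c''\tau^{1/3}}$, so they are negligible.

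The choice $A_0(0)=1$ gives the jet $(1,O(\tau))$. The real and imaginary parts of $\zeta'$ are uniformly linearly independent. So for each coordinate vector $e_i$ we may also choose $A_0(0)=0$, $\re\nabla A_0(0)=e_i$ and $\zeta'\cdot\nabla A_0(0)=0$, which gives the jet $(0,e_i+O(1/\tau))$. Linear combinations of these $d+1$ functions with coefficients $O(\tau)$ have the required jets. Running the construction with $J+1$ in place of $J$ absorbs the extra factor $\tau$.
\end{proof}

\begin{thebibliography}{99}

\bibitem[DF]{DF} H. Donnelly, C. Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. 93 (1988), 161--183.

\bibitem[F]{F} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem[HS]{HS} R. Hardt, L. Simon, \emph{Nodal sets for solutions of elliptic equations}, J. Differential Geom. 30 (1989), 505--522.

\bibitem[He]{He} H. Hezari, \emph{Upper bounds on the size of nodal sets for Gevrey and quasianalytic Riemannian manifolds}, Comm. Math. Phys. (2023).

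\bibitem[Ho]{Ho} L. H\"ormander, \emph{Linear Partial Differential Operators}, Springer, 1963.

\bibitem[Li]{Li} L. Li, \emph{Upper bounds for nodal sets of Laplace eigenfunctions on Denjoy--Carleman manifolds}, arXiv:2611.37097.

\bibitem[L1]{L1} A. Logunov, \emph{Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure}, Ann. of Math. 187 (2018), 221--239.

\bibitem[L2]{L2} A. Logunov, \emph{Nodal sets of Laplace eigenfunctions: proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture}, Ann. of Math. 187 (2018), 241--262.

\bibitem[O1]{O1} OpenAI, \emph{Sharp nodal length on smooth surfaces}, preprint, 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, \emph{Smooth counterexamples to Yau's nodal upper bound in dimensions three and four}, preprint, 2026, github.com/openai/math.

\bibitem[O3]{O3} OpenAI, \emph{Power-law violations of Yau's nodal upper bound}, preprint, 2026, github.com/openai/math.

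\bibitem[R]{R} C. A. Rogers, \emph{A note on coverings}, Mathematika 4 (1957), 1--6.

\end{thebibliography}
\end{document}
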